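# Lagrangian Tori and the Equivalence Problem for the Toric Contact Structures $Y^{p,q}$ on $S^2\times S^3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** A theorem of Boyer states that the toric contact structures $Y^{p,q}$ and $Y^{p',q'}$ are equivalent exactly when $p=p'$. I set out to simplify its proof and found that the statement is false for every $p\ge3$. We prove the correct classification: the two structures are contactomorphic only when $(p,q)=(p',q')$. We also show that the contactomorphism group of $Y^{p,q}$ has a single conjugacy class of $3$-tori.

## 1 Introduction

The manifolds $Y^{p,q}$, indexed by coprime integers $0<q<p$, were found by Gauntlett, Martelli, Sparks and Waldram [GMSW] as Sasaki–Einstein structures on $S^2\times S^3$. Each is a toric contact manifold with vanishing first Chern class. Lerman [L1], completing work of Banyaga–Molino and Boyer–Galicki, classified compact toric contact manifolds up to equivariant contactomorphism. Much less is known once the torus is forgotten. Contact homology detects $p$ [AM, BP], but for toric structures with $c_1=0$ its ranks record only the Ehrhart polynomial of the toric diagram [AMM, AMR], and this does not depend on $q$.

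The main theorem of [Boy], which reappears in [BP], makes three assertions:

1. If $Y^{p,q}$ and $Y^{p',q'}$ are contactomorphic, then $p=p'$.
2. For fixed $p$, all $\phi(p)$ structures $Y^{p,q}$ are contactomorphic.
3. Their contactomorphism group has at least $\phi(p)$ conjugacy classes of maximal $3$-tori.

The first is true. The other two fail whenever $\phi(p)>1$, that is, for all $p\geq3$. So the theorem has no proof as stated, simple or otherwise, and we prove the following in its place.

**Theorem 1.** *Let $0<q<p$ and $0<q'<p'$ be pairs of coprime integers.*

*(i) $Y^{p,q}$ and $Y^{p',q'}$ are contactomorphic if and only if $(p,q)=(p',q')$.*

*(ii) The contactomorphism group of $Y^{p,q}$ has exactly one conjugacy class of $3$-dimensional tori.*

The error in [Boy] lies in Section 4.2. For odd $p$, the manifold $Y^{p,q}$ is presented there as a circle orbibundle over the Hirzebruch surface $S_{2q}$, branched along two sections. Karshon's symplectomorphism $S_{2q}\to S_{2q'}$ is then claimed to preserve the branch divisors. But these have self-intersections $\pm2q$ in one surface and $\pm2q'$ in the other, so no diffeomorphism preserves them unless $q=q'$. The same objection applies for even $p$.

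Our method is as follows. A contactomorphism places a Lagrangian torus belonging to one toric structure inside a crepant resolution of the cone over the other. The disc potential of this torus defines a family of plane curves. Floer theory forces these curves to have at least as many singular points as the mirror curves of the resolution. Comparing the rational curves in the two families recovers $p$ and $q$. Part (i) uses only classical transversality. Contact homology enters once, in part (ii).

Several ingredients are borrowed. Discs on toric fibres were classified by Cho and Oh [CO]. Proposition 5 is a version of Batyrev's relations [Bat], proved with Seidel's construction [Sei] in the manner of McDuff–Tolman [MT]; see [HL, Ton] for Lagrangian versions and [GI] for the semi-Fano case. Discarding sphere bubbles has an effect similar to Woodward's quasimap theory [Woo]. Lemma 4 uses the matrix factorization viewpoint of [CHL], and the map $h$ of Section 4.3 is the Horn–Kapranov uniformization [Kap]. I know of no earlier correction of the theorem.

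## 2 A brief review of toric contact geometry

### 2.1 Toric diagrams and circle reduction

By a *diagram* we mean a convex lattice quadrilateral $\Delta\subset\mathbb R^2$ with primitive edges whose vertices $m_1,\dots,m_4$, listed counterclockwise, affinely generate $\mathbb Z^2$. Let $g$ be its number of interior lattice points.

The vectors $v_i=(1,m_i)$ satisfy one primitive relation $\sum Q_iv_i=0$, with $Q_1,Q_3>0>Q_2,Q_4$. The vector $Q$ determines $\Delta$ up to affine lattice equivalence. The number $|Q_i|$ is twice the area of the triangle on the other three vertices, so Pick's formula gives
$$Q_1+Q_3=-Q_2-Q_4=2g+2 .$$

Let $Y_\Delta$ be the contact reduction of $S^7$ by the circle with weights $Q$. Its symplectization is the toric Kähler cone
$$C_\Delta=\Big\{z\in\mathbb C^4\setminus 0:\ \sum Q_i|z_i|^2=0\Big\}\big/S^1 .$$
It has complex structure $J_\Delta$, radius $r=|z|$ and Liouville form $\frac14d^cr^2$. Complex conjugation reverses the co-orientation, so we may assume that all contactomorphisms preserve it.

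With $k=p-q$, the manifold $Y^{p,q}$ corresponds to the diagram $\Delta_{p,q}$ with vertices
$$(0,0),\quad(k,-1),\quad(p,0),\quad(0,1).$$
Here $Q=(p+q,-p,p-q,-p)$ and $g=p-1$.

### 2.2 The monotone torus

Let $L_\Delta\subset C_\Delta$ be the Lagrangian torus $|z_1|=\dots=|z_4|$, $r=R$. It is the image of a torus $T^4\subset S^3\times S^3$. Since $S^3\times S^3$ is $2$-connected, $L_\Delta$ is null-homotopic in $C_\Delta$, and $H_2(C_\Delta,L_\Delta)$ is freely generated by the classes $\beta_i$ of the four coordinate discs. These have Maslov index $2$, equal areas, and boundaries $v_i\in H_1(L_\Delta)=\mathbb Z^3$. The class $\sum Q_i\beta_i$ generates $H_2(Y_\Delta)$.

Holomorphic discs with boundary on $L_\Delta$ lift to $4$-tuples of Blaschke products and are regular [CO]. Hence those of Maslov index $2$ are the coordinate discs, one in each class $\beta_i$ through each point of $L_\Delta$.

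### 2.3 A crepant resolution

Let $\mathcal A$ be the set of the $p+3$ lattice points of $\Delta_{p,q}$, and put $v_j=(1,j)$ for $j\in\mathcal A$. Set $\sigma_j=m(p-m)$ at an interior point $j=(m,0)$, and $\sigma_j=0$ at the vertices. This function is strictly concave on the unimodular triangulation that joins each point $(m,0)$ to $(0,1)$ and to $(k,-1)$. So the polyhedron $\{\xi:\langle\xi,v_j\rangle\ge\sigma_j\}$ defines a smooth toric Kähler manifold $(X,\omega,J_0)$.

Write $D_j$ for the toric divisors and $E$ for the union of the compact ones, which belong to the interior points. We need four standard facts.

- $X=\tilde X/G$, where $\tilde X\subset\mathbb C^{\mathcal A}$ is a $2$-connected open set and $G\subset(\mathbb C^*)^{\mathcal A}$ is a subtorus acting freely.
- The intersection numbers $\ell_j=\ell\cdot D_j$ identify $H_2(X)=\pi_1(G)$ with $\{\ell\in\mathbb Z^{\mathcal A}:\sum\ell_jv_j=0\}$, a lattice of rank $p$. We have $c_1(\ell)=\sum\ell_j=0$ and $\omega(\ell)=-\sum\sigma_j\ell_j$.
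- $X$ is proper over an affine variety, so it has a proper plurisubharmonic function $\psi\geq0$. The monomial $\chi$ with exponent $(1,0,0)$ is holomorphic and has divisor $\sum D_j$.
- $X\setminus E$ is symplectomorphic to the open subset $\{\langle\xi,v_j\rangle>\sigma_j\text{ for all interior }j\}$ of $C_{\Delta_{p,q}}$, whose complement is bounded. A generator of $H_2(Y^{p,q})$ maps to the vector $Q$, extended by zero.

## 3 Holomorphic discs in the resolution

Throughout this section $K\subset X\setminus E$ is an oriented Lagrangian torus with a spin structure. We assume that $K$ is null-homotopic in $X$ and that, for some $\kappa>0$,
$$\omega(\beta)=\kappa\,\mu(\beta)-\sum_{D_j\subset E}\sigma_j\,\beta\cdot D_j\qquad\text{for all }\beta\in H_2(X,K),\tag{1}$$
where $\mu$ is the Maslov class.

We use the usual transversality, gluing and orientation theory of monotone Floer homology [Oh1, FOOO]. Monotonicity enters that theory through the compactness of moduli spaces of dimension at most one. As $K$ is not monotone in $X$, we first prove this compactness.

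### 3.1 Bubbling

Call an almost complex structure *admissible* if it is tamed by $\omega$ and equals $J_0$ outside a compact subset of $X\setminus E$. Say that a curve $u$ is *tangent* at a point $z$ if $u(z)\in E$ and $d(\chi\circ u)(z)=0$.

**Lemma 2.** *For admissible structures the following hold.*

*(a) Every non-constant holomorphic sphere lies in $E$. Every non-constant holomorphic disc with boundary on $K$ has $\mu\ge2$.*

*(b) Suppose that curves $u_\nu$, which are $J_0$-holomorphic in a fixed neighbourhood of $E$, converge to a curve $u$ with a tree of spheres attached at an interior point $z$. Then $u$ is tangent at $z$.*

*Proof.* A curve not contained in $E$ meets each compact divisor non-negatively. Since non-constant curves have positive area and $\mu$ is even, (a) follows from (1).

For (b), the spheres lie in $E$, so $u(z)\in E$. If $u$ is not tangent at $z$, then on a small disc about $z$ the function $\chi\circ u$ has exactly one zero, and it is simple. For large $\nu$ the function $\chi\circ u_\nu$ is holomorphic on this disc, and by Rouché's theorem it also has exactly one simple zero there.

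Thus on this disc $u$ meets only one toric divisor $D_i$, once, and $u_\nu$ meets only one toric divisor $D_j$, once. The class of the tree is therefore $\ell=\delta_j-\delta_i$, where the $\delta_j$ are the basis vectors of $\mathbb Z^{\mathcal A}$. The relation $\sum\ell_av_a=0$ forces $i=j$. So $\ell=0$, which is impossible because the tree has positive area. ∎

### 3.2 Moduli spaces

In a Weinstein neighbourhood of $K$, let $K'$ be the graph of a small multiple of $d(\cos\vartheta_1+\cos\vartheta_2+\cos\vartheta_3)$. A *strip* is a finite energy solution of Floer's equation on $\Sigma=\mathbb R\times[0,1]$ with boundary on $K$ and $K'$. We allow admissible structures depending on the point of $\Sigma$, and a Hamiltonian term compactly supported in $\operatorname{int}\Sigma\times(X\setminus E)$. On the ends the equation is a fixed translation-invariant one.

For $a\in\mathbb C^*$ and $n\in\mathbb Z^{\mathcal A}$, let $a^n=(a^{n_j})_j\in(\mathbb C^*)^{\mathcal A}$. This element acts on $\tilde X$ and on $X$. We count four kinds of curves.

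- **(I)** Discs of Maslov index $2$ through a given point of $K$ or $K'$.
- **(II)** Strips for the translation-invariant equation, modulo translation.
- **(III)** *Twisted strips.* Fix interior points $z_i$ and vectors $n_i\in\mathbb Z^{\mathcal A}$, and require the equation to be the $J_0$-holomorphic one over a neighbourhood of the $z_i$. A twisted strip is a solution $u$ on $\Sigma\setminus\{z_i\}$ such that $w=\prod(z-z_i)^{-n_i}\cdot u$ extends holomorphically over the $z_i$.
- **(IV)** Strips sending an interior point $z_0$ into a co-oriented submanifold of codimension two, or into a cobordism between two such submanifolds.

We also allow one-parameter families of these problems. In (IV) the point $z_0$ may tend to the boundary component labelled by $K$, provided that the submanifold misses $K$.

Twisted strips are the holomorphic sections of an $X$-bundle over $\Sigma$ with clutching function $\prod(z-z_i)^{n_i}$, as in [Sei]. This description remains valid when the $z_i$ collide.

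**Lemma 3.** *For generic data, these moduli spaces are regular in dimensions at most one, and only finitely many classes occur in them. No spheres appear in their compactifications. The only disc bubbles are discs of type (I), attached either to a constant strip in (II), or to a rigid strip when $z_0$ reaches the boundary in (IV).*

*Proof.* *Bounds.* The maximum principle for $\psi\circ u$ confines all curves to a compact set. In case (III) we apply it to $\prod b_i^{-n_i}\cdot u$, where $b_i$ is a conformal map of $\Sigma$ onto the unit disc vanishing at $z_i$. This map is smooth on $\Sigma$, is $J_0$-holomorphic outside a compact subset of $X$, and has bounded boundary values.

Two strips with the same ends, twisted or not, differ by classes in $H_2(X,K)$ and $H_2(X,K')$, to which (1) applies. They meet the compact divisors non-negatively. In case (III) these divisors sweep out complex hypersurfaces of the bundle, and area is measured by a coupling form. Hence the index bounds the energy from above, and Gromov compactness applies.

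*Transversality.* By Lazzarini's theorem [Laz], the class of a non-constant disc is a positive integer combination of classes of simple discs, and a disc that is not simple has total multiplicity at least two. So discs of index $2$ are simple, by Lemma 2(a).

Every curve passes through the region where the data may be perturbed. The standard argument therefore gives regularity. It also gives transversality for conditions on the $1$-jet at a point mapped near $E$, where $J_0$ is integrable [CM, Section 6]. Tangency at $z$ means that $u(z)$ lies in $E$ and in two toric divisors, or that $u$ is tangent in the usual sense to a compact divisor. Thus tangency at a prescribed point has real codimension four, and tangency at some point has real codimension two.

*Limits.* Take a Gromov limit in a space of dimension at most one, and delete its spheres. The total index is unchanged because $c_1(X)=0$, and every disc bubble has index at least two. The dimension count of the monotone theory therefore applies to what remains. It shows that the disc bubbles are as stated, and that every non-constant component lies in a regular space of dimension at most one.

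A deleted tree of spheres cannot be attached to a constant component, since $K\cup K'$ misses $E$. By Lemma 2(b) it is attached at a point of tangency. This is a codimension two condition, so it does not occur.

One case escapes this count. In (IV) a sphere might form at $z_0$, so that the strip loses its constraint. This raises the dimension by at most two, while tangency at $z_0$ lowers it by four. So this case does not occur either. ∎

### 3.3 The potential

Let $N_\beta$ be the signed number of discs of type (I) in the class $\beta\in H_2(X,K)$. By Lemma 3 it depends neither on the point nor on the generic admissible structure. In particular it is the same for $K'$ as for $K$. For a character $\rho:H_2(X,K)\to\mathbb C^*$ put
$$W(\rho)=\sum_\beta N_\beta\,\rho(\beta),\qquad c(\rho)=\sum_\beta N_\beta\,\rho(\beta)\,\beta\ \in H_2(X,K;\mathbb C).$$

There is an exact sequence
$$0\to H_2(X)\to H_2(X,K)\to H_1(K)\to0.$$
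Call $\rho$ *critical* if $\partial c(\rho)=0$. Equivalently, $\eta\mapsto W(\rho\eta)$ has a critical point at $\eta=1$, where $\eta$ runs over the characters of $H_1(K)$. In that case $c(\rho)\in H_2(X;\mathbb C)$.

Let $\tilde K\subset\tilde X$ be the preimage of $K$. Since $\tilde X$ is $2$-connected, $H_2(X,K)=H_1(\tilde K)$. Lift a strip to $\tilde X$. Its two boundary arcs form a loop near $\tilde K$, and we weight the strip by the value of $\rho$ on this loop. For a twisted strip we use a lift equal to $\prod(z-z_i)^{n_i}\cdot\tilde w$ near the $z_i$, where $\tilde w$ lifts $w$. These weights are multiplicative under gluing.

Weighted counts of type (II) define the Floer differential $d$ on the space spanned by $K\cap K'$. We identify this space with the exterior algebra $V$ on three generators $\varepsilon_1,\varepsilon_2,\varepsilon_3$.

**Lemma 4.** *If $\rho$ is critical, then $d=0$.*

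*Proof.* Give the boundary arc on $K$ an additional weight by a local system $\eta=(\eta_1,\eta_2,\eta_3)$, and call the resulting operator $d_\eta$. The ends of the one-dimensional spaces of type (II) give
$$d_\eta^2=\pm\big(W(\rho\eta)-W(\rho)\big).$$

A rigid strip whose boundary loop represents $\beta$ contributes in degree $1-\mu(\beta)$. Its area differs from $\omega(\beta)$ by a uniformly small amount. By (1) and positivity of intersections, $\mu(\beta)\ge0$, and the area is small if $\mu(\beta)=0$. For a suitable choice of structure near $K$, the strips of small area correspond to Morse trajectories [Oh2]. Hence
$$d_\eta=\sum_i(\eta_i-1)\,\varepsilon_i\wedge\ +\ \text{terms of negative degree}.$$

Differentiating the first identity at $\eta=1$ shows that $d$ anticommutes with each $\partial d_\eta/\partial\eta_i$. Suppose that $d\ne0$, and let $d'$ be its nonzero component of highest degree. Then $d'$ anticommutes with each $\varepsilon_i\wedge$. Its degree is negative, so $d'(1)=0$. Hence $d'=0$, a contradiction. ∎

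### 3.4 The Batyrev relations

**Proposition 5.** *Let $\rho$ be critical, and put $c_j=c(\rho)\cdot D_j$. Then every $c_j$ is nonzero, and*
$$\rho(\ell)=\prod_{j\in\mathcal A}c_j^{\ell_j}\qquad\text{for all }\ell\in H_2(X).$$

*Proof.* For $n\in\mathbb Z^{\mathcal A}$, let $\Phi_n:V\to V$ count rigid strips twisted by $n$ at a single point $z_0$. Since $d=0$, chain homotopic maps are equal. So by Lemma 3 the map $\Phi_n$ is independent of the choices. In particular the continuation map $\Phi_0$ is the identity.

*Step 1: $\Phi_n\Phi_{n'}=\Phi_{n+n'}$.* By gluing, the composition counts strips twisted at two distant points. Move the points together. At the collision the clutching function becomes $(z-z_0)^{n+n'}$. In particular every $\Phi_n$ is invertible.

*Step 2: $\Phi_\ell=\rho(\ell)$ for $\ell\in H_2(X)$.* The element $(z-z_0)^\ell$ lies in $G$ and acts trivially on $X$. So the oriented moduli spaces are those defining $\Phi_0$. Only the lifts change: the boundary loop is shifted by $\ell\in\pi_1(G)$.

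*Step 3: $\Phi_{\delta_j}$ counts ordinary strips with $u(z_0)\in D_j$.* Use the same generic data for both problems. For a rigid twisted strip, $w(z_0)$ lies in the open orbit. So $u=(z-z_0)^{\delta_j}\cdot w$ extends over $z_0$ and meets $D_j$ there. Conversely, a rigid strip with $u(z_0)\in D_j$ is transverse to $D_j$ at $z_0$ and meets no other toric divisor there. Hence $w$ extends.

In toric coordinates with $D_j$ the first coordinate hyperplane, the correspondence is
$$u=\big((z-z_0)w_1,\,w_2,\,w_3\big).$$
The lift $(z-z_0)^{\delta_j}\cdot\tilde w$ is an ordinary lift of $u$, so the weights agree. The linearized operator at $w$ is that at $u$, restricted to sections tangent to $D_j$ at $z_0$. This is a complex linear condition, so the orientations agree as well.

*Step 4: $\Phi_{\delta_j}=c_j$.* The line bundle of $D_j$ is trivial over $K$. So $D_j$ is cobordant to a smooth co-oriented submanifold $D'$ that misses $K$, and we may replace $D_j$ by $D'$ in Step 3.

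Now move $z_0$ to the boundary component labelled by $K$, as in [Aur, Section 6]. Since $D'$ misses $K$, a disc bubble must form and carry the marked point. By Lemma 3 the limits consist of a rigid strip counted by $\Phi_0$ and a disc of type (I) with a marked point on $D'$. Their weighted count is
$$\sum_\beta N_\beta\,\rho(\beta)\,(\beta\cdot D')\,\Phi_0=c_j .$$

Since $V\neq0$, Steps 1 and 4 give $c_j\ne0$ and $\Phi_\ell=\prod c_j^{\ell_j}$. Step 2 finishes the proof. An overall sign convention in Step 4 has no effect, because $\sum\ell_j=0$. ∎

## 4 Toric contact structures on $S^2\times S^3$

### 4.1 Mirror curves

Let $\Delta$ be a diagram with $g\geq1$. Let $H(x,y)$ be a Laurent polynomial with Newton polygon $\Delta$ and vertex coefficients $a_1,\dots,a_4$. Put
$$\Lambda(H)=\prod a_i^{Q_i},\qquad A_+=Q_1Q_3,\qquad A_-=Q_2Q_4 .$$
The number $\Lambda(H)$ is unchanged by rescaling $H$, $x$ or $y$.

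The closure $\Gamma$ of $\{H=0\}$ in the toric surface of $\Delta$ has arithmetic genus $g$. As the edges are primitive, $\Gamma$ meets the boundary divisor of the edge $e_i=m_{i+1}-m_i$ transversally in a single smooth point $w_i$.

**Lemma 6.** *(a) $\Gamma$ is reduced and irreducible. It has at most $g$ singular points, and it is rational if it has $g$. Its normalization, marked by the $w_i$, determines $H$ up to rescaling.*

*(b) If $\Gamma$ is rational, then*
$$\Lambda(H)=\pm\,t^{A_+}(1-t)^{-A_-},\qquad t=\frac{(w_1-w_4)(w_2-w_3)}{(w_1-w_3)(w_2-w_4)} .$$

*(c) A holomorphic family of such polynomials over $\mathbb C^*$ with non-constant $\Lambda$ contains a singular curve.*

*Proof.* (a) A factorization of $H$ would split the four primitive edge vectors into two sets with sum zero. Then $\Delta$ would be a parallelogram whose vertices generate the lattice, and $g$ would be $0$. The genus formula now gives the claims on singular points.

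The monomial with exponent $e$ has order $\det(e_j,e)$ at $w_j$, and no other zeros or poles. So the marked normalization determines $x$ and $y$ up to constant factors.

(b) Use a coordinate $w$ on the normalization in which all $w_j$ are finite. For some $\gamma\in(\mathbb C^*)^2$, the monomial with exponent $e$ equals $\gamma^e\prod_j(w-w_j)^{\det(e_j,e)}$. For $e=e_i$ its value at $w_i$ is $-a_i/a_{i+1}$.

Choose integers $R_i$ with $R_i-R_{i-1}=Q_i$. Then $\sum R_ie_i=0$, so $\gamma$ cancels and
$$\Lambda(H)=\prod_i(a_i/a_{i+1})^{R_i}=\pm\prod_{i<j}(w_i-w_j)^{(R_j-R_i)\det(e_i,e_j)} .$$
Since $\det(e_i,e_{i+1})=|Q_{i-1}|$, the pairs $14$ and $23$ have exponent $A_+$, and the pairs $12$ and $34$ have exponent $-A_-$. The exponents involving any one index sum to zero, because $\sum e_j=\sum R_je_j=0$. So the pairs $13$ and $24$ have exponent $A_--A_+$. This is the stated formula.

(c) Suppose that all the curves are smooth. Pulling back by the exponential gives a holomorphic map from $\mathbb C$ to the Teichmüller space of genus $g$ curves with four marked points. By Bers's embedding theorem that space is a bounded domain, so the map is constant. By (a), $\Lambda$ is then constant. ∎

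**Lemma 7.** *There is a family $H^s$ of Laurent polynomials, with coefficients polynomial in $s$, having the following properties for all but finitely many $s$. The Newton polygon is $\Delta_{p,q}$, all $p+3$ coefficients are nonzero, the curve has exactly $p-1$ singular points, all of them nodes, and*
$$\Lambda(H^s)=\pm\,s^{q^2}(1-s)^{p^2-q^2}.$$
*Moreover, every rational curve with polygon $\Delta_{p,q}$ and generic cross-ratio $t$ is nodal.*

*Proof.* Put
$$x=\frac{(w-1)(w-s)}{w},\qquad y=(w-1)^kw^q,\qquad \bar y(w)=y(s/w).$$
The function $x$ is the quotient map of the involution $w\mapsto s/w$. Hence $y+\bar y=P_s(x)$ for a monic polynomial $P_s$ of degree $p$. We have $P_s(0)=(s-1)^ks^q$ and $y\bar y=(-1)^ks^qx^k$. So $(x,y)$ parametrizes the zero set of
$$H^s=y+(-1)^ks^qx^ky^{-1}-P_s(x),$$
and the formula for $\Lambda$ follows from the vertex coefficients.

The singular points correspond to the multiple roots of the discriminant $(y-\bar y)^2$, viewed as a polynomial in $x$. Double roots give nodes. Put $s=\epsilon^{-2}$ and $w=z/\epsilon$. Then
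$$x=\epsilon^{-1}(z+z^{-1})-1-\epsilon^{-2},\qquad \epsilon^p(y\pm\bar y)\to z^p\pm z^{-p}\quad(\epsilon\to0).$$

For small $\epsilon$, the function $y-\bar y$ therefore has $2p$ simple zeros in $\mathbb C^*$. They are $z=\pm1$ and $p-1$ pairs $z^{\pm1}$. So the discriminant has two simple roots and $p-1$ double roots. Also, every root of $P_s$ equals $-\epsilon^{-2}(1+O(\epsilon))$, so no coefficient of $P_s$ vanishes. These algebraic conditions hold for large $s$, hence for all but finitely many $s$.

Finally, $(w_1,\dots,w_4)=(1,0,\infty,s)$, so $t=(s-1)/s$. The last claim follows from Lemma 6(a). ∎

### 4.2 The potential of a second toric structure

Suppose from now on that $Y_\Delta$ is contactomorphic to $Y^{p,q}$, where $\Delta$ has $g\ge1$. Identify the two symplectizations. For large $r_0$, the region $\{r\geq r_0\}$ of $C_\Delta$ then lies in $X\setminus E$.

Take $K=L_\Delta$ with $R\gg r_0$. It is null-homotopic. It satisfies (1), because $H_2(X,K)$ is generated by $H_2(X)$ and the $\beta_i$, and (1) holds on both. For the same reason, $\mu(\beta)$ is twice the first coordinate of $\partial\beta\in\mathbb Z^3$.

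**Lemma 8.** *We have $N_{\beta_i}=\pm1$. Any other class with $N_\beta\neq0$ has $\partial\beta=(1,m)$ with $m$ in the interior of $\Delta$.*

*Proof.* Choose an admissible structure that equals $J_\Delta$ on $\{r_0\le r\le2R\}$ and is generic on $\{r<r_0\}$. Let $u$ be a disc of index $2$.

First, $u$ does not enter $\{r>R\}$. Otherwise choose a regular value $R'\in(R,2R)$ attained by $r\circ u$, and let $S=u^{-1}\{r\ge R'\}$. Stokes' theorem gives the contradiction
$$0<\int_Su^*\omega=\tfrac14\int_{\partial S}d^c(r^2\circ u)\le0 .$$

If $u$ stays in $\{r\ge r_0\}$, it is one of the coordinate discs of Section 2.2. These are regular, and they do lie in this region when $R\gg r_0$.

Suppose instead that $u$ enters $\{r<r_0\}$. Such discs are regular by the choice of structure. Let $\xi$ be the primitive generator of an edge of the moment cone of $C_\Delta$. The monomial $f=\prod z_i^{\langle\xi,v_i\rangle}$ is $J_\Delta$-holomorphic and homogeneous of positive degree. Its modulus is constant on $K$, and strictly smaller on $\{r=r_0\}$ since $R\gg r_0$.

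Consider the component of $u^{-1}\{r>r_0\}$ containing the boundary circle. On it, $f\circ u$ is holomorphic and non-constant, and its modulus is maximal at every point of that circle. By Hopf's lemma its winding number $\langle\xi,\partial\beta\rangle$ is positive. This holds for all four edges, so $\partial\beta$ lies in the interior of the cone over $\Delta$. Its first coordinate is $\mu(\beta)/2=1$. ∎

Let $\mathcal B=\operatorname{Hom}(H_2(X),\mathbb C^*)\cong(\mathbb C^*)^p$. For $b\in\mathcal B$, let $\lambda(b)$ be the value of $b$ on the weight vector of $Y^{p,q}$. Choose a splitting $H_2(X,K)=H_2(X)\oplus\mathbb Z^3$, and write characters as $\rho=(b,\zeta,x,y)$. Lemma 8 says that
$$W(\rho)=\zeta\,H_b(x,y),$$
where $H_b$ has Newton polygon $\Delta$ for every $b$, and its coefficients are regular functions on $\mathcal B$.

The class $\sum Q_i\beta_i$ generates $H_2(Y_\Delta)=H_2(Y^{p,q})$. Therefore
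$$\Lambda(H_b)=\pm\lambda(b)^{\pm1}.\tag{2}$$
The character $\rho$ is critical exactly when $(x,y)$ is a singular point of $\{H_b=0\}$.

### 4.3 Comparing singular points

Let $\mathcal P$ be the open subset of $\mathbb P H_2(X;\mathbb C)\cong\mathbb P^{p-1}$ on which all the coordinates $c_j$ are nonzero. Define
$$h:\mathcal P\to\mathcal B,\qquad h(c)(\ell)=\prod c_j^{\ell_j}.$$

Let $Z\subset\mathcal B\times(\mathbb C^*)^2$ be the scheme defined by $H_b=\partial_xH_b=\partial_yH_b=0$. The compactified curves are reduced, and they are smooth at the toric boundary. So $Z\to\mathcal B$ is proper with finite fibres, hence finite.

By (2) and Lemma 6(c), applied along a one-parameter subgroup on which $\lambda$ is non-constant, $Z$ is not empty. Let $Z_1$ be an irreducible component with its reduced structure. Since $Z$ is cut out by three equations, $\dim Z_1\ge p-1$.

By Proposition 5, the formula
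$$F(b,x,y)=[c(b,1,x,y)]$$
defines a morphism $F:Z_1\to\mathcal P$, and $h\circ F$ is the projection to $\mathcal B$. Thus $F$ is finite. As $\mathcal P$ is irreducible of dimension $p-1$, **the map $F$ is surjective**.

**Proposition 9.** *Suppose that $Y_\Delta$ is contactomorphic to $Y^{p,q}$ and that $g\geq1$. Then $g\ge p-1$. If $g=p-1$, then $\Delta$ is equivalent to $\Delta_{p,q}$.*

*Proof.* *Step 1: the inequality.* Let $a_j(s)$ be the coefficients of the polynomial $H^s$ of Lemma 7. For generic $s$, define $b(s)\in\mathcal B$ by $b(s)(\ell)=\prod a_j(s)^{\ell_j}$.

At a singular point of $\{H^s=0\}$, the values $c_j$ of the $p+3$ terms of $H^s$ satisfy $\sum c_jv_j=0$ and $h(c)=b(s)$. Distinct singular points give distinct points of $\mathcal P$. So $h^{-1}(b(s))$ has at least $p-1$ points. Since $F$ is surjective, $\{H_{b(s)}=0\}$ has at least $p-1$ singular points. Lemma 6(a) gives $g\ge p-1$.

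*Step 2: two candidates.* Suppose that $g=p-1$. Then $\{H_{b(s)}=0\}$ is rational for generic $s$. This curve and its four boundary points are defined over $\mathbb C(s)$, so its cross-ratio $t$ is a rational function of $s$. By (2) and Lemmas 6(b) and 7,
$$t^{A_+}(1-t)^{-A_-}=\pm\big(s^{q^2}(1-s)^{p^2-q^2}\big)^{\pm1}.$$
In particular $t$ is not constant.

The exponents on the right are coprime, whereas $A_+\ge2g+1>1$. Hence $A_+\ne A_-$. Comparing zeros and poles gives $t^{-1}\{0,1,\infty\}=\{0,1,\infty\}$. By the Riemann–Hurwitz formula this preimage has at least $\deg t+2$ points, so $\deg t=1$. Comparing orders now gives
$$\{A_+,\,A_-,\,|A_+-A_-|\}=\{p^2,\,p^2-q^2,\,q^2\}.$$

After relabelling the vertices we may assume that $A_->A_+$. Then $Q_2Q_4=p^2$ and $Q_2+Q_4=-2p$, so $Q_2=Q_4=-p$. Write $\{Q_1,Q_3\}=\{p+q',p-q'\}$ with $0\le q'<p$. Then $q'^2=p^2-A_+$, which equals $q^2$ or $p^2-q^2$. Since $Q$ is primitive, $\gcd(p,q')=1$. So $\Delta$ is equivalent to $\Delta_{p,q'}$, where either $q'=q$ or $q^2+q'^2=p^2$.

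*Step 3: excluding Pythagorean triples.* Suppose that $q^2+q'^2=p^2$. Then $p\geq5$ is odd, and $q$ and $q'$ have opposite parity. Exchanging the two contact manifolds if necessary, we may assume that $q$ is even and that $\Delta=\Delta_{p,q'}$ with $q'$ odd. Steps 1 and 2 apply to this choice.

We first show that $F$ is birational. As $t$ is not constant, Lemma 7 for $(p,q')$ shows that $\{H_{b(s)}=0\}$ has exactly $p-1$ singular points for generic $s$, all of them nodes. So the fibre of $Z_1$ over $b(s)$ consists of at most $p-1$ reduced points. It maps onto $h^{-1}(b(s))$, which has at least $p-1$ points. Hence some fibre of the finite surjection $F$ is a single reduced point, and $F$ has degree one.

Let $\tau_1,\dots,\tau_4$ be the vertex terms of $H_b$, viewed as functions on $Z_1$. Only $\tau_2$ and $\tau_4$ involve $y$, and the equation $y\,\partial_yH_b=0$ reads $\tau_2=\tau_4$. Therefore
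$$\Lambda(H_b)=\tau_1^{p+q'}\tau_3^{p-q'}\tau_2^{-2p}.$$
All the exponents are even, so this is a square in $\mathbb C(Z_1)$. By (2) and birationality, $\lambda\circ h$ is a square in $\mathbb C(\mathcal P)$.

On the other hand, write $c_1,\dots,c_4$ for the coordinates of $\mathcal P$ at the vertices of $\Delta_{p,q}$. One of the three equations $\sum c_jv_j=0$ is $c_2=c_4$, so
$$\lambda\circ h=c_1^{p+q}c_3^{p-q}c_2^{-2p}.$$
The other two equations can be solved for the coordinates at the interior points $(1,0)$ and $(2,0)$. Hence $c_1,c_2,c_3$ are independent linear forms. So $\lambda\circ h$ has odd order $p+q$ along the hyperplane $c_1=0$, and it is not a square. This contradiction shows that $q'=q$. ∎

### 4.4 Proof of Theorem 1

(i) Suppose that $Y^{p,q}$ and $Y^{p',q'}$ are contactomorphic. Proposition 9, applied in both directions, gives $p=p'$. It then shows that the two diagrams are equivalent. Their weights therefore agree up to order and overall sign, so $q=q'$. The converse is trivial.

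(ii) A $3$-torus $T$ of contactomorphisms makes $Y^{p,q}$ a toric contact manifold. We use the following results of Lerman [L1, Theorem 2.18], [L2]. A simply connected compact toric contact $5$-manifold has a strictly convex good moment cone, which determines it up to equivariant contactomorphism. The primitive facet normals generate $\mathbb Z^3$, and there are $b_2+3$ of them.

Here $b_2=1$, so there are four normals. Since $c_1=0$, they have the form $(1,m_i)$ in a suitable basis [AMM, Section 3]. Goodness says that the edges $m_{i+1}-m_i$ are primitive. Thus $(Y^{p,q},T)$ is equivariantly contactomorphic to $Y_\Delta$ for some diagram $\Delta$.

By [AM] and [AMM, Theorem 1.2 and its corollary], $Y_\Delta$ has a non-degenerate contact form whose closed Reeb orbits all have even non-negative degree, with exactly $g$ of degree zero. The degree zero part of its contact homology algebra is therefore a polynomial ring in $g$ variables. This algebra is a contact invariant [Par], so $g=p-1$.

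By Proposition 9, $\Delta$ is equivalent to $\Delta_{p,q}$. So some contactomorphism of $Y^{p,q}$ conjugates $T$ to the standard torus. ∎
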